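\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[round,authoryear]{natbib}

\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tent}{t_{\mathrm{ent}}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\artanh}{artanh}

\title{The Optimal Relaxation Time of the Jerrum--Sinclair Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Markov chains of Jerrum and Sinclair for matchings and for the ferromagnetic
Ising model are applied at parameter values which depend upon the size of the input.
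In this regime canonical paths lose a factor of the size of the graph, while the more
recent analyses which avoid that loss treat the parameters as constants. An inductive
method which has neither drawback is presented. It shows that the chain on matchings has
relaxation time at most $4m\max\{1,\lambda\}$ on every graph with $m$ edges, bipartite
or not, and for all edge weights bounded by $\lambda$. This is optimal to within a
factor of eight. The subgraphs chain for the Ising model with field parameter $h$ and
maximum degree $\Delta$ is shown to have relaxation time at most $8(\Delta+1)m/h^2$ at
every temperature, which is of the optimal order for bounded degree.

The same argument bounds the mixing times of both chains, at a cost of only logarithmic
factors. As an application, a perfect matching of any graph can be sampled in expected
time $\tO(\Delta R)$, and the number of perfect matchings approximated in expected time
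$\tO(mR/\varepsilon^2)$, given a bound $R$ on the ratio of near-perfect to perfect
matchings.
\end{abstract}

\section{Introduction}

Determining how long a Markov chain must be run can be difficult when the parameters of
its target approach a degenerate limit. Two important examples are the chains of
\citet{JS89,JS93}, on which much of the theory of approximate counting was built. The
first samples matchings with an activity $\lambda$, and is used to find perfect
matchings by taking $\lambda$ polynomially large in the number of vertices, $n$. The
second samples the subgraphs representation of the Ising model with a field parameter
$h$, and is used to study the model without a field by taking $h$ of order $1/n$. In both
cases the dependence upon the parameter matters as much as the dependence upon the graph.

On a graph with $m$ edges, canonical paths bound the two relaxation times by
$O(\lambda nm)$, for $\lambda\ge1$, and by $O(m^2/h^4)$. Recent work, reviewed in
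Section~\ref{sec:existing}, removes the extra factor of the size of the graph when the
parameters are fixed. To our knowledge, the correct joint dependence has remained open for
both chains. In this paper it is determined for the first chain on all graphs, and for
the second on graphs of bounded degree.

More specifically, for every $m\ge4$ and $\lambda\ge1$ the largest relaxation time of the
matchings chain over graphs with $m$ edges is shown to lie between $\lambda m/2$ and
$4\lambda m$. The upper bound is a consequence of a Poincar\'e inequality with constant
one, which holds for every graph and for arbitrary positive edge weights. The relaxation
time of the subgraphs chain is shown to be at most $8(\Delta+1)m/h^2$, where $\Delta$ is
the maximum degree, and at least $m/(10h^2)$ on cycles. For bounded degree and $h=1/n$ the
classical bound of order $n^6$ is thus replaced by the optimal $n^3$.

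The method is an induction in which one vertex or edge is revealed at a time. The quantity
carried through the induction is the variance together with a second term, which compares
the mean of a function with its mean in the presence of a defect. Each step moves the
defect once, and the chance that the defect is absorbed pays for the move. No path
length enters the bound. The same induction applies to entropy, and so controls mixing from
a cold start.

Section~\ref{sec:background} fixes notation and introduces the two models.
Section~\ref{sec:existing} describes the chains and what is known about them.
Section~\ref{sec:method} develops the induction and proves the main results,
Propositions~\ref{prop:JS} and~\ref{prop:ising}. Their sharpness and their consequences
for perfect matchings are the subject of Section~\ref{sec:app}.

\section{Background}\label{sec:background}

\subsection{Preliminaries}

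Throughout, $G=(V,E)$ is a simple graph with $n$ vertices, $m$ edges and maximum degree
$\Delta$. We write $u\sim v$ for adjacency, $G-v$ for the graph with the vertex $v$
deleted, and $\mu(f)$ for the mean of a function $f$ under a distribution $\mu$. The
notation $\tO$ hides factors polylogarithmic in its argument and in the reciprocal of the
accuracy. Arithmetic operations and random draws have unit cost.

Consider an irreducible Markov kernel $P$ on a finite set, reversible with respect to
$\pi$. For a symmetric function $\Psi$ of two positive arguments, define
\[
 \cE^{\Psi}(f)=\sum_{\{x,y\}}\pi(x)P(x,y)\,\Psi(f(x),f(y)),
\]
where the sum is over unordered pairs of distinct states. The same definition applies to a
continuous-time chain, with rates in place of $P(x,y)$. Two choices are of interest:
\[
 \Psi_2(a,b)=(a-b)^2,\qquad \Psi_1(a,b)=(a-b)\log(a/b).
\]
The \emph{relaxation time} $\trel$, which is the reciprocal of the spectral gap, and the
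\emph{entropy decay time} $\tent$ are the least constants for which
\[
 \Var_\pi(f)\le\trel\,\cE^{\Psi_2}(f),\qquad \Ent_\pi(f)\le\tent\,\cE^{\Psi_1}(f)
\]
hold for all positive $f$. Here $\Ent_\pi(f)=\pi(f\log f)-\pi(f)\log\pi(f)$. Positivity is
no restriction in the first inequality, since a constant may be added to $f$.

Mixing times will refer to the chain in continuous time, so that running $P$ for time $t$
means taking a Poisson$(t)$ number of steps. The relative entropy of the law at time $t$
with respect to $\pi$ is at most $e^{-t/\tent}$ times its initial value \citep{BT06}. By
Pinsker's inequality, the chain started at $x$ is therefore within total variation
distance $\varepsilon$ of $\pi$ once
\begin{equation}\label{eq:mix}
 t\ge\tent\log\Big(\varepsilon^{-2}\log\frac1{\pi(x)}\Big).
\end{equation}
For the comparison with lazy chains in discrete time, see \citet[Theorem~20.3]{LP17}.

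\subsection{Monomer--Dimer Model}

Given edge weights $\lambda_e>0$, the monomer--dimer distribution on the matchings of $G$ is
\[
 \mu_G(M)=\frac1{Z(G)}\prod_{e\in M}\lambda_e .
\]
Let $\bar\lambda=\max\{1,\max_e\lambda_e\}$ and $\Lambda=\max_v\sum_{u\sim v}\lambda_{uv}$.
Conditioning on a vertex $c$ being unmatched gives $\mu_{G-c}$, which we also regard as a
distribution on matchings of $G$. Conditioning on the presence of the edge $ci$ gives
$\mu_{G-c-i}$ on the remaining edges. Consequently
\begin{equation}\label{eq:rec}
 Z(G)=Z(G-c)+\sum_{i\sim c}\lambda_{ci}Z(G-c-i)\le(1+\Lambda)Z(G-c).
\end{equation}
In particular, $\mu_{G-c}\le(1+\Lambda)\mu_G$ pointwise and $Z(G)\le(1+\Lambda)^n$.

\subsection{Ising Model}

Up to an explicit factor, the partition function of the ferromagnetic Ising model with
couplings $J_e$ and fields $B_v$ is the normalising constant of the distribution
\begin{equation}\label{eq:sub}
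 \pi(A)\propto\prod_{e\in A}t_e\prod_{v:\ \deg_A(v)\text{ odd}}h_v,\qquad A\subseteq E,
\end{equation}
where $t_e=\tanh J_e$ and $h_v=\tanh B_v$ \citep{JS93}. We allow any $t_e\in(0,1]$ and any
$h_v\in[h,1]$, where $h\in(0,1)$. The symmetric difference of $A$ and $\{e\}$ is written
$A\oplus e$, and $A_e$ is the indicator that $e\in A$.

\section{Existing Monte Carlo Methods}\label{sec:existing}

\subsection{The Jerrum--Sinclair Chain for Matchings}

One step of the chain is given in Algorithm~\ref{alg:JS}.

\begin{algorithm}[ht]
\caption{The Jerrum--Sinclair Chain}\label{alg:JS}
\begin{enumerate}
\item With probability $1/2$ remain at the current matching $M$. Otherwise, sample
$e\in E$ uniformly.
\item Propose:
\begin{enumerate}
\item $M'=M-e$ if $e\in M$;
\item $M'=M+e$ if both endpoints of $e$ are unmatched;
\item $M'=M+e-e'$ if exactly one endpoint of $e$ is matched, by the edge $e'$;
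\item $M'=M$ in the remaining case.
\end{enumerate}
\item Move to $M'$ with probability $\min\{1,\mu_G(M')/\mu_G(M)\}$.
\end{enumerate}
\end{algorithm}

For a uniform activity $\lambda\ge1$, canonical paths give $\trel=O(\lambda nm)$ and a mixing
time of $\tO(\lambda n^2m)$ \citep{JS89,JS96}. For fixed $\lambda$ much more is known.
\citet{CLV21a} proved that the Glauber dynamics, which omits the exchanges 2(c), mixes in
$O(m\log n)$ steps when $\Delta$ is also fixed. \citet{CFJMYZ25} combined canonical paths
with a local-to-global argument to bound the mixing time of Algorithm~\ref{alg:JS} by
$\tO(\Delta^2m)$. More recently, \citet{CCZ26} obtained a relaxation time of
$O_\lambda(m)$ with no restriction on the degree, although with a constant which grows at
least exponentially in $\lambda$; and \citet{MY26} gave a sampler running in near-linear time.

Perfect matchings can also be approximately counted by other algorithms, which place no
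condition on the graph: in time $\tO(n^3)$ in the bipartite case \citep{CGVY26}, and in
polynomial time in general \citep{OpenAI26,LM26}. These results do not concern
Algorithm~\ref{alg:JS}.

\subsection{The Subgraphs Chain}

The chain of \citet{JS93} for \eqref{eq:sub} remains at $A$ with probability $1/2$.
Otherwise it samples an edge $e$ uniformly and moves to $A\oplus e$ with probability
$\min\{1,\pi(A\oplus e)/\pi(A)\}$. Their canonical paths, used with the congestion bound of
\citet{Sin92}, give $\trel=O(m^2/h^4)$. When the degree, the temperature and the field are
all fixed, single-edge dynamics mixes in $O(m\log n)$ steps \citep{CLV21b}. Fast samplers
for the Ising model have also been built from different dynamics, both with a fixed field
\citep{CZ23} and without a field \citep{FGZ26}.

\subsection{Inductive Methods}

Proving a functional inequality by conditioning on one coordinate at a time is the
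martingale method of \citet{LY93}; see \citet{HS23} for its use with entropy. Comparisons
between the means of a function over perfect and over defective configurations are central to
the recent analyses of the permanent by \citet{CVY26} and \citet{CGVY26}. The way in which the
defect moves below is that of the alternating paths of \citet{JS89}, and the subgraphs which
it visits are those of the recursion of \citet{HL72} and the path tree of \citet{God81}. For
the Ising model we use the configurations with a source familiar from the worm algorithm
\citep{PS01}, and a splitting of the field which is a form of the ghost spin construction of
\citet{Gri67}. The contribution here is an inductive hypothesis for which these
ingredients combine with no loss from one step to the next.

\section{Methodology}\label{sec:method}

We first isolate the two operations from which the induction is built, in a form that covers
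variance and entropy together. These are then applied to each of the two chains.

\subsection{A Generic Inductive Step}

Let $\psi$ be a convex function on $(0,\infty)$, let $\varphi$ and $\Psi$ be non-negative
functions on $(0,\infty)^2$, and let $C>0$ and $L\ge1$ be constants. We require the following.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item[(a)] $\varphi(x,x)=0$; the map $a\mapsto\varphi(x,a)$ is convex; and the map
$x\mapsto\varphi(x,a)-\psi(x)$ is convex.
\item[(b)] $\Psi$ is symmetric and jointly convex, and $\Psi(x,x)=0$.
\item[(c)] If $x,a,a'>0$, $a'\le e^Lx$, $\theta\in(0,1]$ and $b=\theta x+(1-\theta)a'$, then
\[
 \varphi(x,a)\le(1-\theta)\varphi(x,a')+\frac C\theta\,\Psi(b,a).
\]
\end{enumerate}
\end{assumption}

Write $D(x,a)=x\log(x/a)-x+a$. This function is non-negative and jointly convex, and satisfies
\begin{equation}\label{eq:D}
 D(x,a)+D(a,x)=\Psi_1(x,a),\qquad D(x,a)\ge\frac{(x-a)^2}{2\max\{x,a\}} .
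\end{equation}

\begin{proposition}\label{prop:scalar}
For every $L\ge1$, Assumption~\ref{ass} holds in each of the following cases.
\begin{align*}
 \text{Variance:}&\quad\psi(x)=x^2,&&\varphi(x,a)=(x-a)^2,&&\Psi=\Psi_2,&&C=1.\\
 \text{Entropy:}&\quad\psi(x)=x\log x,&&\varphi(x,a)=D(x,a)+\tfrac1LD(a,x),&&\Psi=\Psi_1,&&C=10L.
\end{align*}
\end{proposition}

\begin{proof}
Parts (a) and (b) are immediate, since $(x-a)^2-x^2$ and $D(x,a)-x\log x$ are affine in $x$.
For the variance, (c) follows by applying the convexity of the square to
\[
 x-a=(1-\theta)(x-a')+\theta\cdot\frac{b-a}\theta .
\]

For the entropy, both sides of (c) are homogeneous of degree one, so we may take $x=1$. Then
$\theta\le b\le e^L$. Put $u(s)=\varphi(1,s)$. Its derivative, and its remainder after
linearisation at $b$, are
\[
 u'(b)=1-\frac1b+\frac{\log b}L,\qquad
 B(s):=u(s)-u(b)-u'(b)(s-b)=\frac{D(b,s)}b+\frac{D(s,b)}L .
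\]
As $u(1)=0$ and $b=\theta+(1-\theta)a'$, we have
$(1-\theta)u(a')-u(b)=\theta B(1)+(1-\theta)B(a')\ge\theta B(1)$. Moreover,
$B(a)\le\Psi_1(b,a)/\theta$, by \eqref{eq:D} and $b\ge\theta$. Hence
\[
 u(a)\le(1-\theta)u(a')-\theta B(1)+u'(b)(a-b)+\frac{\Psi_1(b,a)}\theta,
\]
and it is enough to show that
\begin{equation}\label{eq:lin}
 u'(b)(a-b)\le\theta B(1)+\frac{9L}\theta\,\Psi_1(b,a).
\end{equation}

If $a>2b$, then $u'(b)\le2$ and $\Psi_1(b,a)\ge(a-b)\log2$. The left side of \eqref{eq:lin} is
then at most $3\Psi_1(b,a)$, which suffices.

Suppose that $a\le2b$. By \eqref{eq:D},
\[
 \Psi_1(b,a)\ge\frac{(a-b)^2}{2b},\qquad B(1)\ge\frac{(b-1)^2}{2Lb};
\]
for the second bound, use the first term of $B(1)$ when $b\le1$ and the second when $b\ge1$.
Next, $|\log b|\le(1-b)/b$ when $b\le1$, while $\log b\le(1+\log b)(b-1)/b\le2L(b-1)/b$ when
$1\le b\le e^L$. It follows that $|u'(b)|\le3|b-1|/b$, and so
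\[
 u'(b)(a-b)\le\frac{3|b-1|\,|a-b|}b\le\frac{\theta(b-1)^2}{2Lb}+\frac{9L(a-b)^2}{2\theta b}.
\]
This gives \eqref{eq:lin}.
\end{proof}

From now on either case of Proposition~\ref{prop:scalar} is fixed. For distributions $\mu$ and
$\nu$ on a finite set, and a positive function $f$, define
\[
 \cH_\mu(f)=\mu(\psi(f))-\psi(\mu(f)),\qquad
 Q_\mu(f,\nu)=\cH_\mu(f)+\varphi(\mu(f),\nu(f)).
\]
Thus $\cH_\mu(f)$ is the variance or the entropy of $f$, and
$\cH_\mu(f)=Q_\mu(f,\mu)\le Q_\mu(f,\nu)$. We call $\nu$ the \emph{reference}. The first
operation below decomposes $\mu$ and leaves the reference alone. The second moves the reference.

\begin{proposition}\label{prop:ops}\leavevmode
\begin{enumerate}
\item[(i)] If $\mu=\sum_ox_o\mu_o$ is a mixture of distributions, then
$Q_\mu(f,\nu)\le\sum_ox_oQ_{\mu_o}(f,\nu)$.
\item[(ii)] Let $(F,F')$ be a random pair in which $F$ has law $\nu$ and the law of $F'$ is a
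mixture $\theta\mu+\sum_jy_j\nu_j$. Suppose that $\theta>0$ and that $\nu_j\le e^L\mu$ pointwise
for every $j$. Then
\[
 Q_\mu(f,\nu)\le\theta\,\cH_\mu(f)+\sum_jy_jQ_\mu(f,\nu_j)+\frac C\theta\,\E\,\Psi(f(F'),f(F)).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a=\nu(f)$. Then $Q_\mu(f,\nu)$ is the sum of $\mu(\psi(f))$, which is linear in $\mu$, and
$\varphi(\mu(f),a)-\psi(\mu(f))$, which is convex in $\mu$ by Assumption~\ref{ass}(a). This
proves (i).

For (ii), let $x=\mu(f)$ and $a'=\sum_jy_j\nu_j(f)/(1-\theta)$, taking $a'=x$ if $\theta=1$. Then
$a'\le e^Lx$ and $\theta x+(1-\theta)a'=\E f(F')$. By Assumption~\ref{ass}(c), followed by Jensen's
inequality for $\varphi(x,\cdot)$ and for $\Psi$,
\[
 \varphi(x,a)\le\sum_jy_j\varphi(x,\nu_j(f))+\frac C\theta\,\E\,\Psi(f(F'),f(F)).
\]
Adding $\cH_\mu(f)$ to both sides, and using $\theta+\sum_jy_j=1$, gives the result.
\end{proof}

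\subsection{Matchings}

Suppose that $c$ is unmatched in $M$ and that $i\sim c$. Denote by $M^{c\to i}$ the matching
obtained by deleting the edge of $M$ at $i$, if there is one, and adding $ci$. Define
\begin{equation}\label{eq:Dm}
 \cD_G(f)=\sum_M\mu_G(M)\sum_{c\text{ unmatched in }M}\ \sum_{i\sim c}
 \lambda_{ci}\,\Psi\big(f(M^{c\to i}),f(M)\big).
\end{equation}

\begin{proposition}\label{prop:match}
Let $e^L\ge1+\Lambda$. For every weighted graph $G$, every vertex $c$ and every positive $f$,
\[
 Q_{\mu_G}(f,\mu_{G-c})\le C\,\cD_G(f).
\]
In particular, $\cH_{\mu_G}(f)\le C\,\cD_G(f)$.
\end{proposition}

\begin{proof}
We use induction on the number of vertices, noting that deleting vertices does not increase
$\Lambda$. The second assertion follows from the first when $G$ has a vertex, and is trivial when
it has none.

Condition on the status of $c$. With probability $x_0=Z(G-c)/Z(G)$ it is unmatched; in this case
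put $G_0=G-c$, and let $f_0$ be the restriction of $f$. With probability
$x_i=\lambda_{ci}Z(G-c-i)/Z(G)$ it is matched to $i$; in this case put $G_i=G-c-i$ and
$f_i(M)=f(M+ci)$. Let $\mu_o$ be the conditional law of the matching given the outcome $o$, so
that $\mu_0=\mu_{G-c}$. By Proposition~\ref{prop:ops}(i),
\begin{equation}\label{eq:split}
 Q_{\mu_G}(f,\mu_0)\le x_0\cH_{\mu_0}(f)+\sum_{i\sim c}x_iQ_{\mu_i}(f,\mu_0).
\end{equation}
The inductive hypothesis gives $\cH_{\mu_0}(f)\le C\,\cD_{G_0}(f_0)$.

Fix $i\sim c$, let $F$ have law $\mu_0$, and let $F'=F^{c\to i}$. The vertex $i$ is unmatched in $F$
with probability
\[
 \theta_i=\frac{Z(G-c-i)}{Z(G-c)},
\]
and given this event $F'$ has law $\mu_i$. Given instead that $i$ is matched to $j$ in $F$, the
matching $F'$ consists of $ci$ together with a sample from $\mu_{G_i-j}$. Call this law $\nu_j$.
By \eqref{eq:rec}, applied to $G_i$, we have $\nu_j\le e^L\mu_i$. The inductive hypothesis for $G_i$
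shows that
\[
 \cH_{\mu_i}(f)=\cH_{\mu_{G_i}}(f_i)\qquad\text{and}\qquad
 Q_{\mu_i}(f,\nu_j)=Q_{\mu_{G_i}}(f_i,\mu_{G_i-j})
\]
are both at most $C\,\cD_{G_i}(f_i)$. Proposition~\ref{prop:ops}(ii) therefore yields
\[
 Q_{\mu_i}(f,\mu_0)\le C\,\cD_{G_i}(f_i)+\frac C{\theta_i}\,\E\,\Psi\big(f(F^{c\to i}),f(F)\big).
\]
Substituting this in \eqref{eq:split}, and observing that $x_i/\theta_i=x_0\lambda_{ci}$, we obtain
\[
 \frac1C\,Q_{\mu_G}(f,\mu_0)\le\sum_ox_o\cD_{G_o}(f_o)
 +x_0\sum_{i\sim c}\lambda_{ci}\,\E\,\Psi\big(f(F^{c\to i}),f(F)\big).
\]
The first sum consists of those terms of \eqref{eq:Dm} for which the inserted edge meets neither
$c$ nor its partner. The second consists of those in which the unmatched vertex that moves is $c$
itself. These collections are disjoint and all terms are non-negative, so the right side is at most
$\cD_G(f)$.
\end{proof}

The Poincar\'e inequality obtained in this way involves no constant depending upon the graph or
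the weights. For example, consider the continuous-time chain which deletes each matched edge at
rate one and inserts each edge $e$ with an unmatched endpoint at rate $\lambda_e$, displacing an
edge if necessary. Its Dirichlet form is $\cD_G/2$, and so its spectral gap is always at least
$1/2$. For Algorithm~\ref{alg:JS} we have the following.

\begin{proposition}\label{prop:JS}
Let $L=\max\{1,\log(1+\Lambda)\}$. On every graph, and for all positive edge weights, the
Jerrum--Sinclair chain satisfies
\[
 \trel\le4\bar\lambda m,\qquad\tent\le40L\bar\lambda m .
\]
Started from the empty matching, it is within $\varepsilon$ of $\mu_G$ in total variation after time
$40L\bar\lambda m\log(nL/\varepsilon^2)$. If all weights are at least one, this holds from every
starting state.
\end{proposition}

\begin{proof}
Each pair $\{M,M'\}$ joined by a transition has coefficient
$\min\{\mu_G(M),\mu_G(M')\}/(2m)$ in $\cE^\Psi$. We compare this with its coefficient in \eqref{eq:Dm}.

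If $M'=M+e$, the pair occurs once for each endpoint of $e$, with total coefficient
\[
 2\lambda_e\mu_G(M)=2\max\{1,\lambda_e\}\min\{\mu_G(M),\mu_G(M')\}.
\]
If $M'=M+e-e'$, it occurs once in each direction. Since $\lambda_e\mu_G(M)=\lambda_{e'}\mu_G(M')$,
the total coefficient is
\[
 2\lambda_e\mu_G(M)=2\max\{\lambda_e,\lambda_{e'}\}\min\{\mu_G(M),\mu_G(M')\}.
\]
Thus $\cD_G\le4\bar\lambda m\,\cE^\Psi$, and Propositions~\ref{prop:scalar} and~\ref{prop:match} give
the two bounds. The statements about mixing follow from \eqref{eq:mix} and $\log Z(G)\le nL$.
\end{proof}

\subsection{The Ising Model}

The induction requires a class of models which is closed under revealing an edge. A \emph{system}
$K$ consists of a graph, edge weights $t_e\in(0,1]$, and a function
$s_v:\mathbb{Z}/2\mathbb{Z}\to(0,\infty)$ at each vertex. It gives an edge set $A$ the weight
\[
 w(A)=\prod_{e\in A}t_e\prod_vs_v(\deg_A(v)).
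\]
Let $Z$ be the total weight and $\mu_K=w/Z$. Write $\bar s(i)=s(i+1)$. Replacing $s_u$ by $\bar s_u$
places a defect at $u$; the resulting weight, total and distribution are denoted by $w^u$, $Z^u$ and
$\mu_K^u$. If $e=uv$, then toggling $e$ moves the defect from $u$ to $v$:
\begin{equation}\label{eq:move}
 w^u(A)\,t_e^{1-A_e}=w^v(A\oplus e)\,t_e^{A_e}.
\end{equation}
The counterpart of \eqref{eq:Dm} is
\begin{equation}\label{eq:Di}
 \cD_K(f)=\frac1Z\sum_u\sum_{e\ni u}\sum_Aw^u(A)\,t_e^{1-A_e}\,\Psi\big(f(A\oplus e),f(A)\big).
\end{equation}

A defect will be absorbed by the field, of which a fixed portion is reserved for each incident edge.
Fix $\beta\in(0,\infty)$ and let $g=\tanh\beta$. The \emph{strength} of $s$ is
$\kappa(s)=\artanh(\min s/\max s)\in(0,\infty]$, and a system is \emph{admissible} if
$\kappa(s_v)\ge\beta(\deg(v)+1)$ for every $v$. If $\kappa(s)>\beta$, then
$r=(s-g\bar s)/(1-g^2)$ is positive. Direct substitution and the subtraction formula for $\tanh$ give
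\begin{equation}\label{eq:ghost}
 s=r+g\bar r,\qquad\bar s=gs+(1-g^2)\bar r,\qquad\kappa(r)=\kappa(s)-\beta .
\end{equation}

\begin{proposition}\label{prop:sys}
Let $e^L\ge1+g^{-2}$. For every admissible system $K$, every vertex $u$ and every positive $f$,
\[
 Q_{\mu_K}(f,\mu_K^u)\le\frac Cg\,\cD_K(f).
\]
In particular, $\cH_{\mu_K}(f)\le(C/g)\,\cD_K(f)$.
\end{proposition}

\begin{proof}
We use induction on the number of edges. With no edges there is nothing to prove. If $u$ is isolated
then $\mu_K^u=\mu_K$, and the claim follows from the claim at any vertex which is not isolated. We
may therefore choose an edge $e=uv$.

For $x\in\{0,1\}$, fixing $A_e=x$ gives a system $K_x$ on the remaining edges. When $x=1$ the
functions $s_u$ and $s_v$ are replaced by $t_e\bar s_u$ and $\bar s_v$. Let $w_x$, $Z_x$, $\mu_x$ and
$f_x$ be the corresponding weight, total, distribution and restriction of $f$. We identify edge sets
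of $K_x$ with edge sets of $K$ having $A_e=x$. The strengths are unchanged, so $K_x$ is admissible
and has strength $\beta$ to spare at both $u$ and $v$.

First, we find two references to which the inductive hypothesis can be applied. Let $z\in\{u,v\}$,
and apply \eqref{eq:ghost} to the function at $z$ in $K_x$. Replacing that function by $r$ or by
$\bar r$ gives two admissible systems $K'$ and $K''$, with totals $Z'$ and $Z''$. Write
$\nu_{x,z}=\mu_{K''}$, which is also $\mu_{K'}^z$. The weight, and the triple sum in \eqref{eq:Di},
are linear in the function at $z$. Hence, with $p=gZ''/(Z'+gZ'')$,
\[
 \mu_x=(1-p)\mu_{K'}+p\,\mu_{K''},\qquad\cD_{K_x}=(1-p)\cD_{K'}+p\,\cD_{K''}.
\]
By Proposition~\ref{prop:ops}(i) and the inductive hypothesis for $K'$ and $K''$,
\begin{equation}\label{eq:ref}
 \cH_{\mu_x}(f_x)\le Q_{\mu_x}(f_x,\nu_{x,z})
 \le(1-p)\,Q_{\mu_{K'}}(f_x,\mu_{K'}^z)+p\,\cH_{\mu_{K''}}(f_x)\le\frac Cg\,\cD_{K_x}(f_x).
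\end{equation}
Also, $Z''/Z'\ge\tanh\kappa(r)\ge g$. Thus $p\ge g^2/(1+g^2)$, and $\nu_{x,z}\le e^L\mu_x$.

Next, let $F$ have law $\mu_K^u$, and obtain $F'$ from $F$ by setting the indicator of $e$ to $x$.
By \eqref{eq:move}, the law of $F'$ is
\[
 \frac{w_x^u+t_e^{1-2x}w_x^v}{Z^u}.
\]
The second identity in \eqref{eq:ghost} expresses $w_x^z$ as the sum of $gw_x$ and a positive
multiple of $\nu_{x,z}$. The law of $F'$ is therefore a mixture of $\mu_x$, $\nu_{x,u}$ and
$\nu_{x,v}$ in which $\mu_x$ has coefficient
\[
 \theta_x=g\,(1+t_e^{1-2x})\,\frac{Z_x}{Z^u}.
\]
Since $F'=F$ unless $F_e=1-x$, Proposition~\ref{prop:ops}(ii) and \eqref{eq:ref} give
\[
 Q_{\mu_x}(f,\mu_K^u)\le\frac Cg\,\cD_{K_x}(f_x)
 +\frac C{g\,(1+t_e^{1-2x})Z_x}\sum_{A:\ A_e=1-x}w^u(A)\,\Psi\big(f(A\oplus e),f(A)\big).
\]

Finally, average over $x$ with weights $Z_x/Z$, using Proposition~\ref{prop:ops}(i). As
$(1+t_e^{1-2x})^{-1}\le t_e^x$ for $x\in\{0,1\}$, we find that
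\[
 \frac gC\,Q_{\mu_K}(f,\mu_K^u)\le\sum_x\frac{Z_x}Z\,\cD_{K_x}(f_x)
 +\frac1Z\sum_Aw^u(A)\,t_e^{1-A_e}\,\Psi\big(f(A\oplus e),f(A)\big).
\]
The first sum consists of the terms of \eqref{eq:Di} which toggle an edge other than $e$. The second
consists of the terms indexed by the pair $(u,e)$. Together they are at most $\cD_K(f)$.
\end{proof}

\begin{proposition}\label{prop:ising}
Let $L=\log(1+(\Delta+1)^2/h^2)$. On every graph, and for all $t_e\in(0,1]$ and $h_v\in[h,1]$, the
subgraphs chain satisfies
\[
 \trel\le\frac{8(\Delta+1)m}{h^2},\qquad\tent\le\frac{80L(\Delta+1)m}{h^2}.
\]
Started from the empty set, it is within $\varepsilon$ of $\pi$ in total variation after time
$80L(\Delta+1)mh^{-2}\log(m/\varepsilon^2)$.
\end{proposition}

\begin{proof}
Take $s_v(0)=1$, $s_v(1)=h_v$ and $\beta=\artanh(h)/(\Delta+1)$. This system is admissible and has
distribution $\pi$. The concavity of $\tanh$ gives $g\ge h/(\Delta+1)$, so that $e^L\ge1+g^{-2}$, and
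$L\ge1$ because $\Delta\ge1$.

We have $w^u\le w/h$ for every $u$, and $t_e\le1$. The common value of the two sides of
\eqref{eq:move} is therefore at most $\min\{w(A),w(A\oplus e)\}/h$. Each pair $\{A,A\oplus e\}$ occurs
four times in \eqref{eq:Di}, and has coefficient $\min\{\pi(A),\pi(A\oplus e)\}/(2m)$ in $\cE^\Psi$.
Hence $\cD_K\le(8m/h)\,\cE^\Psi$, and the two bounds follow from Propositions~\ref{prop:scalar}
and~\ref{prop:sys}. The statement about mixing follows from \eqref{eq:mix} and
$\pi(\emptyset)\ge2^{-m}$.
\end{proof}

\section{Applications}\label{sec:app}

In this section the bounds are first tested against two simple families of graphs. They are then
applied to perfect matchings in graphs which need not be bipartite.

\subsection{Extremal Examples}

\begin{proposition}\label{prop:lower}\leavevmode
\begin{enumerate}
\item[(i)] If one component of $G$ is a four-cycle and all edge weights equal $\lambda\ge1$, then the
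Jerrum--Sinclair chain has $\trel\ge\lambda m/2$.
\item[(ii)] On a cycle of length $m\ge1/h$, with all $t_e=1$ and all $h_v=h$, the subgraphs chain has
$\trel\ge m/(10h^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $f$ be the indicator that the four-cycle carries a specified one of its two perfect
matchings. This event has probability $q=\lambda^2/(1+4\lambda+2\lambda^2)\le1/2$. It can be left only
by deleting one of two edges, which happens with probability $1/(\lambda m)$ in each step. Thus
$\Var(f)=q(1-q)$ and $\cE^{\Psi_2}(f)=q/(\lambda m)$.

For (ii), let $\sigma_e=(-1)^{A_e}$ and $f=\sum_e\sigma_e$, which has mean zero. The weight of $A$ has
a factor $h$ for each pair of consecutive edges with different signs. The associated transfer matrix
has eigenvalues $1\pm h$. With $\rho=(1-h)/(1+h)$, edges $d$ steps apart therefore satisfy
\[
 \E\,\sigma_e\sigma_{e'}=\frac{\rho^d+\rho^{m-d}}{1+\rho^m}\ge\rho^d .
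\]
Since $\rho\le e^{-2h}$ and $1-\rho\le2h$, it follows that
\[
 \Var(f)\ge\frac{m(1-\rho^m)}{1-\rho}\ge\frac{(1-e^{-2})m}{2h}.
\]
Each vertex has odd degree with probability at most $(1-\rho)/2\le h$. In at least one member of every
pair $\{A,A\oplus e\}$ the edge $e$ has an endpoint of odd degree, and $f$ differs by two across the
pair. Hence $\cE^{\Psi_2}(f)\le\frac4{2m}\cdot m\cdot2h=4h$. The result follows because
$(1-e^{-2})/8>1/10$.
\end{proof}

Together with Proposition~\ref{prop:JS}, part (i) determines the worst-case relaxation time of the
Jerrum--Sinclair chain to within a factor of eight, for every $m\ge4$ and $\lambda\ge1$. The mixing
time is bounded below by a constant multiple of the relaxation time, so the worst-case mixing time is
determined up to logarithmic factors.

\subsection{Sampling Perfect Matchings}

Let $G$ have a perfect matching, and let $N_j$ be the number of matchings with $n/2-j$ edges. Suppose
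that a number $R\ge N_1/N_0$ is given. Deleting an edge from a perfect matching is an injective
operation, and so $R\ge n/2$. By the theorem of \citet{HL72}, the polynomial $W(z)=\sum_jN_jz^j$ has only
real negative zeros. Thus
\[
 W(z)=N_0\prod_{i=1}^{n/2}(1+r_iz),\qquad r_i>0,\qquad\sum_ir_i\le R .
\]
Write $\mu_\lambda$ for the monomer--dimer distribution with all weights equal to $\lambda$, and let
$U=n/2-|M|$. Under $\mu_\lambda$, the variable $U$ is a sum of independent Bernoulli variables with means
$r_i/(\lambda+r_i)$. In particular,
\begin{equation}\label{eq:U}
 \mu_\lambda(U)\le\min\{n/2,R/\lambda\},\qquad\log\mu_\lambda(e^U)\le(e-1)R/\lambda .
\end{equation}

At $\lambda=2R$ a sample is perfect with probability at least $1/2$, so the classical mixing bound gives
a sampler with running time $\tO(mn^2R)$. Proposition~\ref{prop:JS} reduces this to $\tO(mR)$. A further
saving is made in Algorithm~\ref{alg:pm}, which avoids proposing edges whose endpoints are both matched.

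\begin{algorithm}[ht]
\caption{The Event-Driven Sampler}\label{alg:pm}
Given $R$ and $\varepsilon\in(0,1)$, set $J=\lceil\log_2(2R)\rceil$, $L=\log(1+2^J\Delta)$,
$\eta=\varepsilon/(8n)$ and $\tau=20L\log(nL/\eta^2)$.
\begin{enumerate}
\item Initialise $M=\emptyset$.
\item For $\lambda=1,2,4,\dots,2^J$, run the following chain for time $\tau$:
\begin{enumerate}
\item each edge of $M$ is deleted at rate $2$;
\item for each unmatched $c$ and each $i\sim c$, $M$ is replaced by $M^{c\to i}$ at rate $\lambda$.
\end{enumerate}
\item If $M$ is perfect, return it; otherwise go to step 1.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:sample}
Algorithm~\ref{alg:pm} returns a perfect matching whose law is within $\varepsilon$ of uniform in total
variation. Given adjacency arrays for $G$, its expected running time is $\tO(\Delta R)$.
\end{proposition}

\begin{proof}
The chain in step 2 is reversible with respect to $\mu_\lambda$, and its Dirichlet form is at least
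$\cD_G/2$. By Proposition~\ref{prop:match} it has $\tent\le20L$. By \eqref{eq:mix}, each stage therefore
ends within $\eta$ of its target, whatever its initial state. The last target is uniform on perfect
matchings when conditioned on $U=0$, and by \eqref{eq:U} it gives that event probability at least $1/2$.
Hence the output is within $4\eta\le\varepsilon$ of uniform, and the expected number of repetitions is
bounded by a constant.

To simulate the chain, let each unmatched vertex ring at rate $\lambda\Delta$ and select one of $\Delta$
positions in its adjacency array, doing nothing if that position is empty. With arrays of the matched
edges and of the unmatched vertices, each event takes constant time. Events occur at rate at most
$n+2\lambda\Delta U$. For $\lambda=1$ this is $O(\Delta R)$.

Consider a later stage, and suppose first that it starts exactly from $\mu_{\lambda/2}$. The density of
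$\mu_{\lambda/2}$ with respect to $\mu_\lambda$ is at most $2^U$, and relative entropy does not increase in
time. So the law $\nu_t$ at any time during the stage satisfies
$\KL(\nu_t\|\mu_\lambda)\le\mu_{\lambda/2}(U)\le2R/\lambda$. By the variational formula for relative
entropy and \eqref{eq:U},
\[
 \nu_t(U)\le\KL(\nu_t\|\mu_\lambda)+\log\mu_\lambda(e^U)\le4R/\lambda .
\]
The expected event rate is then at most $n+8\Delta R$. The actual initial law is within $\eta$ of
$\mu_{\lambda/2}$, which changes this rate by at most $\eta(n+n\lambda\Delta)=O(\Delta R)$, since
$\lambda\le4R$. Each repetition thus has expected cost $O((J+1)\tau\Delta R)$.
\end{proof}

\subsection{Counting Perfect Matchings}

The usual product estimator \citep{JS96} can be arranged so that fewer samples are drawn at those
activities where each sample is more expensive. The linear dependence upon $\lambda$ in
Proposition~\ref{prop:JS} is precisely what is needed for these two effects to cancel.

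\begin{proposition}\label{prop:count}
Given $R\ge N_1/N_0$ and $\varepsilon\in(0,1)$, the number $N_0$ of perfect matchings can be estimated to
relative error $\varepsilon$, with probability at least $3/4$, in expected time $\tO(mR/\varepsilon^2)$.
\end{proposition}

\begin{proof}
Let $\ell=\log(800mR/\varepsilon^2)$ and $z_0=20m/\varepsilon$, and define
\[
 \delta_t=\frac{\varepsilon^2}{10^4\,\ell R\min\{1,z_t\}},\qquad z_{t+1}=e^{-\delta_t}z_t .
\]
Stop at the first index $T$ for which $z_T\le\varepsilon/(20R)$. Then $\delta_t\le1/2$ for $t<T$, and
$\sum_{t<T}\delta_t=\log(z_0/z_T)\le\ell$. Let $U_t$ be the value of $U$ in a sample from $\mu_{1/z_t}$, with
these samples independent, and set
\[
 \widehat N=z_0^{n/2}\prod_{t<T}e^{-\delta_tU_t}.
\]
As $\E e^{-\delta_tU_t}=W(z_{t+1})/W(z_t)$, we have $\E\widehat N=W(z_T)\,z_0^{n/2}/W(z_0)$. Both $W(z_T)/N_0$
and $W(z_0)/z_0^{n/2}$ lie in $[1,e^{\varepsilon/20}]$. Hence $\E\widehat N$ is within a factor
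$e^{\varepsilon/20}$ of $N_0$.

If $Y$ is a Bernoulli variable with mean $p$, and $0\le\delta\le1/2$, then
\[
 \frac{\E e^{-2\delta Y}}{(\E e^{-\delta Y})^2}\le1+p(e^\delta-1)^2\le e^{2p\delta^2}.
\]
By \eqref{eq:U}, $\E U_t\le R\min\{1,z_t\}$, and so
\[
 \frac{\E\widehat N^2}{(\E\widehat N)^2}\le\exp\Big(2\sum_{t<T}\delta_t^2R\min\{1,z_t\}\Big)
 \le\exp(2\varepsilon^2/10^4).
\]
Chebyshev's inequality shows that $\widehat N$ is within relative error $\varepsilon/2$ of its mean, and
therefore within relative error $\varepsilon$ of $N_0$, with probability at least $0.99$.

It remains to generate the samples. Drawing each to total variation accuracy $1/(100T)$ adds at most $0.01$
to the probability of failure. By Proposition~\ref{prop:JS}, sample $t$ then has expected cost
$m\max\{1,1/z_t\}$, up to logarithmic factors. Finally,
\[
 T\le\sum_{t<T}\max\{1,1/z_t\}=\frac{10^4\,\ell R}{\varepsilon^2}\sum_{t<T}\delta_t
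 \le\frac{10^4\,\ell^2R}{\varepsilon^2},
\]
which gives the stated running time.
\end{proof}

\section{Conclusion}

The worst-case relaxation time of the Jerrum--Sinclair chain for matchings has been shown to be of order
$m\max\{1,\lambda\}$, with an upper bound valid for every graph and all edge weights. That of the subgraphs
chain has been shown to be of order $m/h^2$ on graphs of bounded degree, with an upper bound valid at every
temperature. In both cases the mixing time is controlled up to logarithmic factors by the same induction.

Some questions remain. We do not know whether the factor $L$ in the entropy bounds is needed, or whether the
factor $\Delta+1$ can be removed from Proposition~\ref{prop:ising}. The algorithms of Section~\ref{sec:app}
run in polynomial time only when $R$ is polynomially bounded. Proposition~\ref{prop:match} shows that the
obstacle in the remaining cases is the cost of simulating the fast moves of unmatched vertices, since the
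continuous-time chain has a constant spectral gap however large the weights may be.

\end{document}
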